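\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}\def\R{{\mathbb R}}\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\PP{{\mathbb P}}
\def\cD{{\mathcal D}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cP{{\mathcal P}}\def\cQ{{\mathcal Q}}\def\cR{{\mathcal R}}\def\cX{{\mathcal X}}
\def\be{{\mathbf e}}\def\br{{\mathbf r}}\def\bw{{\mathbf w}}
\newcommand{\op}{{\rm op}}
\renewcommand{\d}{\,{\rm d}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{The Square-Root Threshold for Multiplicative Exponential Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

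\begin{abstract}
Let $f$ be a multiplicative function with $f(n)\ll_\epsilon n^\epsilon$. We prove that the $L^1$-mean of $\sum_{n\le x}f(n)e(n\alpha)$ is $O(x^{1/2-\eta})$ for some $\eta>0$ if and only if $f(p)$ is close, with a power saving on average, either to $0$ or to $\chi(p)p^{it}$ for a fixed Dirichlet character $\chi$ and a fixed real number $t$. This solves a problem of Bazin and Klurman. Unless $f(p)$ is close to $0$ in this sense, we also determine the exact exponent of growth of every moment below the second.
\end{abstract}

\maketitle

\section{Introduction}

For an arithmetic function $f$, write
\[
S_f(\alpha;x)=\sum_{n\le x}f(n)e(n\alpha)
\qquad\text{and}\qquad
\kappa(f)=\limsup_{x\to\infty}\frac{1}{\log x}\log\int_0^1|S_f(\alpha;x)|\d\alpha,
\]
where $e(\alpha)=e^{2\pi i\alpha}$. We study this exponent on the class $\cF$ of multiplicative functions satisfying
\begin{equation}\label{class}
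f(n)\ll_\epsilon n^\epsilon\quad\text{for all }\epsilon>0,
\qquad
\sum_p|f(p)|p^{-\sigma}=\infty\quad\text{for all }\sigma<1.
\end{equation}
On this class one has $0\le\kappa(f)\le\frac12$. The second condition in \eqref{class} only removes a degenerate case. When it fails, one has $\sum_{n\le x}|f(n)|^2\ll x^{1-c}$ for some $c>0$, and so $\kappa(f)<\frac12$ by Parseval's identity.

By a \emph{twisted character} we mean a function $\psi(n)=\chi(n)n^{it}$, with $\chi$ a primitive Dirichlet character and $t\in\R$. Such functions have exponent $0$, while Balog and Ruzsa \cite{BR} showed that the $k$-free integers have exponent $\frac1{k+1}$. The first general converse is due to Pandey and Radziwi\l\l\ \cite{PR2}. They proved that a $1$-bounded multiplicative function with positive mean square and very small $L^1$-mean must resemble a twisted character at large primes. Bazin and Klurman \cite[Theorem 1.3]{BK} then showed that if $f$ is completely multiplicative, with $|f|\le1$ and $\sum_{n\le x}|f(n)|^2\ge cx$ for large $x$, and if $\kappa(f)$ is at most a small constant $\epsilon_0(c)$, then
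\begin{equation}\label{BK-eq}
\sum_p\frac{|f(p)-\psi(p)|}{p}<\infty
\end{equation}
for some twisted character $\psi$.

Bazin and Klurman leave open the problem of finding the true threshold, already for completely multiplicative $f:\N\to\{-1,1\}$, and they suggest that it is $\frac12$. Our main result confirms this throughout $\cF$, and replaces \eqref{BK-eq} by a stronger condition which is also sufficient.

\begin{theorem}\label{main-thm}
Let $f\in\cF$. Then $\kappa(f)<\frac12$ if and only if there are a twisted character $\psi$ and a real number $\sigma<1$ such that
\begin{equation}\label{close}
\sum_p\frac{|f(p)-\psi(p)|}{p^\sigma}<\infty.
\end{equation}
\end{theorem}

As in the work of Balog and Perelli \cite{BP}, a small $L^1$-mean confines the $L^2$-mass of $S_f$ to few frequencies. When $\kappa(f)$ is close to $\frac12$, however, there may be nearly $x$ of these frequencies, and pointwise minor arc bounds say nothing about them. We use instead an estimate for the way in which a sparse set of frequencies behaves under multiplication by primes. Put $\T_N=N^{-1}\Z/\Z$, and call a set $A\subseteq\T_N$ \emph{$\delta$-dispersed} if
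\begin{equation}\label{dispersed}
\#\{\alpha\in A:\|q\alpha\|\le qT/N\}\le qTN^{-\delta}\qquad(q\in\N,\ T\ge1).
\end{equation}
The case $q=1$, $T=N$ shows that such a set has at most $N^{1-\delta}$ elements.

\begin{lemma}\label{dilation}
For each $\delta\in(0,1)$ there are integers $j_1>j_0\ge4/\delta$ and a constant $c>0$ with the following property. Let $P$ be a large integer, let $\cP_j$ $(j_0<j\le j_1)$ be disjoint sets of primes in $(P/2,P]$, and let $A_j\subseteq\T_{P^j}$ $(j_0\le j\le j_1)$ be $\delta$-dispersed. Define matrices $K_j$ by
\[
K_j(\beta,\alpha)=\#\{p\in\cP_j:\|p\alpha-\beta\|\le P^{1-j}\}\qquad(\beta\in A_{j-1},\ \alpha\in A_j).
\]
Then one has that
\[
\|K_{j_0+1}K_{j_0+2}\cdots K_{j_1}\|_\op\le P^{j_1-j_0-c}.
\]
\end{lemma}

A large sieve argument gives $\|K_j\|_\op\ll P$, so the content of the lemma is the saving $P^{-c}$. Its proof combines lattice point counting with an entropy argument.

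When \eqref{close} holds, the exponent can be computed. Define the multiplicative function $h$ by the Dirichlet convolution $f=\psi*h$, so that $h(p^k)=f(p^k)-\psi(p)f(p^{k-1})$, and put
\begin{equation}\label{sf}
s_f=\inf\Big\{s>1:\sum_{d\ge1}|h(d)|^sd^{1-s}<\infty\Big\}.
\end{equation}
We shall see that $s_f<2$. If \eqref{close} holds for no choice of $\psi$ and $\sigma$, we put $s_f=2$.

\begin{theorem}\label{moment-thm}
For every $f\in\cF$ one has $\kappa(f)=1-1/s_f$. More generally,
\[
\limsup_{x\to\infty}\frac1{\log x}\log\int_0^1|S_f(\alpha;x)|^s\d\alpha=
\begin{cases}
s(1-1/s_f)&\text{if }0<s\le s_f,\\
s-1&\text{if }s_f\le s\le2.
\end{cases}
\]
\end{theorem}

For the $k$-free integers one has $s_f=1+\frac1k$, and we recover the exponents found in \cite{BR} and by Keil \cite{Keil}.

\begin{remark}
Bazin and Klurman \cite[Theorem 1.4]{BK} construct a completely multiplicative $f:\N\to\{-1,1\}$ for which \eqref{BK-eq} fails for every $\psi$, although its $L^1$-mean is $o(\sqrt x)$, and is $x^{o(1)}$ along a sequence of scales. Thus in Theorem \ref{main-thm} the power saving cannot be weakened to $o(\sqrt x)$, and the upper limit defining $\kappa(f)$ cannot be replaced by a lower limit.
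\end{remark}

For the functions in the question of Bazin and Klurman, the answer takes a simple form.

\begin{corollary}\label{sign-cor}
Let $f:\N\to\{-1,1\}$ be completely multiplicative. Let $\vartheta\in[0,1]$ be the infimum of those $\sigma>0$ for which $\sum_{f(p)\ne\chi(p)}p^{-\sigma}$ converges for some real primitive character $\chi$. Then
\[
\kappa(f)=\frac{\vartheta}{1+\vartheta}.
\]
\end{corollary}
\begin{proof}
If \eqref{close} holds, then $\sum_p|\psi(p)^2-1|/p$ converges. Hence $L(s-2it,\chi^2)$ has a pole at $s=1$, so that $t=0$ and $\chi$ is real. It follows that \eqref{close} can be satisfied precisely when $\vartheta<1$. In that case $|h(p^k)|=|f(p)-\chi(p)|$ for all $k\ge1$. Thus $s_f=1+\vartheta$ in all cases.
\end{proof}

Since we need neither boundedness nor positive density, our results also give the exponent $\frac12$ for the divisor functions $d_k$ with $k\ge2$, and for the indicator function of the sums of two squares. We record one further example.

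\begin{corollary}\label{aut-cor}
Let $d\ge2$, and let $\lambda_\pi(n)$ be the Dirichlet coefficients of the $L$-function of a unitary cuspidal automorphic representation $\pi$ of ${\rm GL}_d$ over $\Q$. If $\lambda_\pi(n)\ll_\epsilon n^\epsilon$, then $\kappa(\lambda_\pi)=\frac12$.
\end{corollary}
\begin{proof}
The growth hypothesis bounds the Satake parameters by $1$. The pole of the Rankin--Selberg $L$-function at $s=1$ \cite{JS} then shows that $\sum_p|\lambda_\pi(p)|^2/p$ diverges, so $\lambda_\pi\in\cF$. If \eqref{close} held, then $L(s+it,\pi\otimes\bar\chi)$, with finitely many Euler factors removed, would be unbounded as $s\to1^+$. But this function is entire \cite{GJ}.
\end{proof}

\noindent By the work of Deligne \cite{Del} and of Newton and Thorne \cite{NT}, this applies to all symmetric powers of non-CM holomorphic newforms of weight at least $2$. We mention two points of comparison.
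\begin{itemize}
\item For classical cusp forms and for $d_2$, Pandey \cite{Pan} has obtained asymptotic formulae of size $\sqrt x$. For general $d$, Pandey and Radziwi\l\l\ \cite{PR2} indicate the lower bound $x^{1/(d+3/2)-o(1)}$, valid at every scale and with no growth hypothesis.
\item For the Liouville function, the exponent $\frac14$ was obtained at every scale in \cite{PR1}, and Krause, Li, Sun and Wang \cite{KLSW} proved that $\kappa\ge\frac13$. This function has $\vartheta=1$ in Corollary \ref{sign-cor}.
\end{itemize}

In \S2 we collect the tools that we need. In \S3 we compute the moments of functions satisfying \eqref{close}. In \S4 we deduce from Lemma \ref{dilation} that all other functions in $\cF$ have exponent $\frac12$, which completes the proofs of both theorems. Lemma \ref{dilation} is proved in \S5, which is independent of \S\S3 and 4.

The letter $p$ always denotes a prime, and $\epsilon$ an arbitrarily small positive number. Implicit constants may depend on $f$, on $\epsilon$, and on any character or parameter that has been fixed. We write $\|\alpha\|$ for the distance from $\alpha$ to $\Z$, $\|\cdot\|_s$ for the norm of $L^s(\R/\Z)$ or of $\ell^s$, and $\|\cdot\|_\op$ for the $\ell^2$ operator norm. The \emph{cell} of a point $\alpha\in\T_N$ is the interval $[\alpha,\alpha+1/N)$.

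\section{Standard Tools and Preparatory Lemmata}

We begin with two classical results.

\begin{lemma}\label{sampling}
Let $\Phi$ be a trigonometric polynomial of degree at most $x$, where $x\ge1$. Suppose that $\cX\subset\R/\Z$ has $O(1)$ points in each interval of length $1/x$. Then for $s\in\{1,2\}$ one has that
\[
\sum_{\alpha\in\cX}|\Phi(\alpha)|^s\ll x\|\Phi\|_s^s.
\]
\end{lemma}
\begin{proof}
Sum the bound $|\Phi(\alpha)|\le\int_\alpha^{\alpha+1/x}(x|\Phi|+|\Phi'|)$ over $\cX$, and use Bernstein's inequality $\|\Phi'\|_1\le2\pi x\|\Phi\|_1$. For $s=2$, apply this to $\Phi^2$.
\end{proof}

\begin{lemma}[Ingham \cite{Ing}]\label{primes}
If $P$ is large and $P^{-1/3}\le\zeta\le1$, then the interval $(P,(1+\zeta)P]$ contains $\gg\zeta P/\log P$ primes.
\end{lemma}

For a finite set $\cQ\subset\N$, we write
\[
\Theta(\cQ)=\bigcup_{q\in\cQ}\T_q\qquad\text{and}\qquad D(\cQ)=\sum_{q\in\cQ}q.
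\]

\begin{lemma}\label{fractions}
Let $\rho>0$. At most $2\rho D(\cQ)D(\cQ')$ pairs $(\theta,\theta')\in\Theta(\cQ)\times\Theta(\cQ')$ satisfy $0<\|\theta-\theta'\|\le\rho$. Moreover, if $D=D(\cQ)\le1/(2\rho)$, then for measurable $E\subseteq[-\rho,\rho]$ and $\Phi\in L^2(\R/\Z)$ one has that
\[
\sum_{\theta\in\Theta(\cQ)}\int_E|\Phi(\theta+\xi)|\d\xi\ll\min\big\{(|E|D)^{1/2}\|\Phi\|_2,\ \|\Phi\|_1+\rho D\|\Phi\|_2\big\}.
\]
\end{lemma}
\begin{proof}
Subtraction maps $\T_q\times\T_{q'}$ onto $\T_{[q,q']}$ with fibres of size $(q,q')$, which gives the first claim. Let $\nu$ be the sum of the indicator functions of the sets $\theta+E$. Then $\int\nu\le|E|D$, and the first claim gives $\int\nu(\nu-1)\le4\rho|E|D^2$. Hence $\|\nu\|_2^2\ll|E|D$ and $\|\max\{\nu-1,0\}\|_2\ll\rho D$. Both bounds now follow from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{twist}
For any Dirichlet character $\chi$ one has $\|S_{f\chi}(\cdot;x)\|_1\ll_\chi\|S_f(\cdot;x)\|_1$. If $f\in\cF$, then $f(n)$ and $f(n)n^{it}$ have the same exponent $\kappa$. In particular, twisted characters have exponent $0$.
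\end{lemma}
\begin{proof}
For the first claim, expand $\chi$ in additive characters. The second follows from the identity
\[
\sum_{n\le x}f(n)n^{it}e(n\alpha)=x^{it}S_f(\alpha;x)-it\int_1^xS_f(\alpha;y)y^{it-1}\d y.\qedhere
\]
\end{proof}

We next record how multiplicativity relates different scales. If $f\in\cF$, then by orthogonality
\begin{equation}\label{fibre}
\frac1p\sum_{b=0}^{p-1}S_f\Big(\alpha+\frac bp;x\Big)=f(p)S_f\Big(p\alpha;\frac xp\Big)+B_p(p\alpha),
\end{equation}
where $B_p(\beta)=\sum_{n\le x/p}(f(pn)-f(p)f(n))e(n\beta)$. Only multiples of $p$ contribute to this sum, so
\begin{equation}\label{Bp}
\|B_p\|_\infty\ll x^{1+\epsilon}p^{-2}\qquad\text{and}\qquad\|B_p\|_2\ll x^{1/2+\epsilon}p^{-1}.
\end{equation}

Finally, $H$ and $I$ denote Shannon entropy and mutual information. We use their basic properties freely; see Chapter 2 of \cite{CT}. The following variational formula links entropy to operator norms, and is valid with logarithms to any base.

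\begin{lemma}\label{variational}
Let $K\ne0$ be the matrix counting the edges of a finite bipartite multigraph. For a random edge $\be$ with endpoints $X$ and $Y$, one has that
\[
H(\be)\le\tfrac12H(X)+\tfrac12H(Y)+\log\|K\|_\op.
\]
Equality holds for some distribution of $\be$.
\end{lemma}
\begin{proof}
Let $u^2$ and $v^2$ be the laws of $X$ and $Y$, with $u,v\ge0$. By Jensen's inequality, $H(\be)-\frac12H(X)-\frac12H(Y)$ is at most $\log\sum_{x,y}K(y,x)u(x)v(y)$, which is at most $\log\|K\|_\op$. For equality, take non-negative unit vectors with $Ku=\|K\|_\op v$ and $K^*v=\|K\|_\op u$, and give each edge from $x$ to $y$ the probability $u(x)v(y)/\|K\|_\op$.
\end{proof}

\section{Moment Estimates Near a Character}

In this section we suppose that $f\in\cF$ satisfies \eqref{close}. Since $h(p^k)\ll p^{k\epsilon}$, the Euler product of the series in \eqref{sf} converges for $s>\max\{\frac32,1+\sigma\}$, and so $s_f<2$. We split the divisor sum $f=\psi*h$, bound its tail in $\ell^2$, and interpolate between first and second moments. This is the method used for $k$-free integers by Balog and Ruzsa \cite{BR}, Keil \cite{Keil} and Doyle \cite{Doyle}, except that we split according to the size of $h(d)/d$ rather than the size of $d$.

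\begin{lemma}\label{upper}
For $1\le s\le2$ and any arithmetic function $g$, one has, uniformly in $g$, that
\[
\int_0^1|S_{\psi*g}(\alpha;x)|^s\d\alpha\ll x^{s-1+\epsilon}\sum_{d\le x}|g(d)|^sd^{1-s}.
\]
\end{lemma}
\begin{proof}
We have $S_{\psi*g}(\alpha;x)=\sum_{d\le x}g(d)S_\psi(d\alpha;x/d)$, so the case $s=1$ follows from Lemma \ref{twist}. When $s=2$, Parseval's identity and the divisor bound show that the integral is
\[
\ll x^\epsilon\sum_{n\le x}\sum_{d|n}|g(d)|^2\le x^{1+\epsilon}\sum_{d\le x}|g(d)|^2d^{-1}.
\]
Now apply the Riesz--Thorin theorem to the map $(g(d)/d)_{d\le x}\mapsto S_{\psi*g}$, giving the point $d$ the mass $d$.
\end{proof}

Taking $g=h$ and letting $s$ decrease to $s_f$, we see that $\kappa(f)\le1-1/s_f<\frac12$. This proves one direction of Theorem \ref{main-thm}. We turn to the matching lower bound.

\begin{lemma}\label{lower}
One has that $\kappa(f)\ge1-1/s_f$.
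\end{lemma}
\begin{proof}
We may suppose that $s_f>1$, and by Lemma \ref{twist} that $\psi=\chi$ is a primitive character modulo $q$. Define the \emph{index} of a sequence $(c_d)$ to be the infimum of those $s>1$ with $\sum_dd|c_d|^s<\infty$. Thus $b_d=h(d)/d$ has index $s_f$. For $1<s\le2$, H\"older's inequality gives
\begin{equation}\label{holder}
\sum_rr\Big(\sum_k|c_{rk}|\Big)^s\ll\sum_{r,k}rk^{1+\epsilon}|c_{rk}|^s\ll\sum_dd^{1+2\epsilon}|c_d|^s.
\end{equation}
If the index is less than $2$, then $c_d\ll d^{-1/2}$, so the right side is $\ll\sum_dd|c_d|^{s-4\epsilon}$. Hence summing over multiples does not increase the index. Define $a_r$ by the first of the relations
\[
a_r=\sum_k\bar\chi(k)b_{rk},\qquad b_d=\sum_k\mu(k)\bar\chi(k)a_{dk}.
\]
The second follows by M\"obius inversion, the double sum being absolutely convergent by two applications of \eqref{holder}. We conclude that $(a_r)$ also has index $s_f$.

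Put $\cR=\{r:|a_r|>1/y\}$. By the last paragraph, we may let $y\to\infty$ along a sequence on which $D(\cR)=y^{s_f+o(1)}$. Fix a small $\nu>0$, and set
\[
z=y^{1+\nu},\qquad x=z^{s_f}y^{2\nu},\qquad\cD=\{d:|b_d|>1/z\}.
\]
Then
\begin{equation}\label{tail}
D(\cD)\le z^{s_f+o(1)}\qquad\text{and}\qquad\sum_{d\notin\cD}d^{1+2\epsilon}|b_d|^2\ll z^{s_f-2+5\epsilon}.
\end{equation}
Write $f=f_1+f_2$, where $f_1=\chi*(h1_\cD)$. In terms of the Gauss sum $\tau(\bar\chi)$, we have
\[
f_1(n)=\frac1{\tau(\bar\chi)}\sum_{d\in\cD}b_d\sum_{c\bmod qd}\bar\chi(c)e\Big(\frac{cn}{qd}\Big).
\]
The total coefficient of a reduced fraction $c/(qr)$ in this expansion is $\bar\chi(c)a_r'/\tau(\bar\chi)$, where $a_r'=\sum_{rk\in\cD}\bar\chi(k)b_{rk}$. By \eqref{holder} and \eqref{tail},
\begin{equation}\label{aprime}
\sum_rr|a_r-a_r'|^2\le z^{s_f-2+o(1)}.
\end{equation}

There are $y^{s_f+o(1)}$ reduced fractions $c/(qr)$ modulo $1$ with $r\in\cR$. By Lemma \ref{fractions}, at most $y^{s_f-\nu+o(1)}$ of them lie within $y^\nu/x$ of a different point of $\Theta(q\cR\cup q\cD)$. Let $\cX$ be the set of the remaining fractions. Fix a smooth function $W$, compactly supported in $(0,1)$ and with integral $1$, and put $\widetilde S_g(\alpha)=\sum_ng(n)W(n/x)e(-n\alpha)$. For $\theta=c/(qr)\in\cX$, Poisson summation gives
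\[
|\widetilde S_{f_1}(\theta)|=xq^{-1/2}|a_r'|+O(1).
\]
By partial summation, $\|\widetilde S_f\|_1\le x^{\kappa(f)+o(1)}$. By Lemma \ref{upper} and \eqref{tail}, $\|\widetilde S_{f_2}\|_2^2\le xz^{s_f-2+o(1)}$. We sum over $\cX$, using Lemma \ref{sampling}, the bound \eqref{aprime} and the Cauchy--Schwarz inequality, to find that
\[
y^{s_f-1+o(1)}\le\sum_{c/(qr)\in\cX}|a_r|\ll x^{\kappa(f)+o(1)}+|\cX|^{1/2}z^{s_f/2-1+o(1)}.
\]
The last term is $y^{s_f-1-\nu(1-s_f/2)+o(1)}$, which is negligible since $s_f<2$. Therefore $\kappa(f)((1+\nu)s_f+2\nu)\ge s_f-1$, and the lemma follows on letting $\nu\to0$.
\end{proof}

\section{The Inverse Theorem}

We now suppose that $f\in\cF$ satisfies
\begin{equation}\label{hyp}
\int_0^1|S_f(\alpha;x)|\d\alpha\ll x^{1/2-\eta}
\end{equation}
for some $0<\eta<\frac1{10}$, and we put $\gamma=\eta/100$. We first show that, unless \eqref{close} holds, $S_f$ is small near any sparse system of rationals. Its mass then lies on a dispersed set, and this will contradict Lemma \ref{dilation}.

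We treat two kinds of average $m(x)$ together. Each comes with a function $g$ and a parameter $R$.
\begin{itemize}
\item[(a)] Given a Dirichlet character $\chi$, let $g=f\bar\chi$, $R=1$ and $m(x)=x^{-1}\sum_{n\le x}g(n)$.
\item[(b)] Given a finite non-empty set $\cQ\subset\N$ and numbers $T\ge1$ and $R\ge TD(\cQ)$, let $g=|f|$ and
\[
m(x)=R^{-1/2}\sum_{\theta\in\Theta(\cQ)}\int_{-T/x}^{T/x}|S_f(\theta+\xi;x)|\d\xi.
\]
\end{itemize}
Implicit constants, and the meaning of ``large'', do not depend on $\cQ$, $T$ or $R$ unless indicated. For $x\ge2R$ and $1/x\le\zeta\le1$, we have
\begin{equation}\label{cont}
m(x)\ll x^\epsilon,\qquad m(x')-m(x)\ll x^\epsilon\zeta^{1/2}\quad(x\le x'\le(1+\zeta)x).
\end{equation}
This is trivial in case (a). In case (b) it follows from Lemma \ref{fractions}, because $S_f$ changes by $O(x^{1/2+\epsilon}\zeta^{1/2})$ in $L^2$, and the range of $\xi$ changes by a set of measure $O(\zeta T/x)$.

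Case (a) of the next lemma is a variant of \cite[Proposition 1]{PR1} and \cite[Proposition 1.6]{BK}.

\begin{lemma}\label{relation}
Let $x$ be large, let $R\le x^{1-\eta/3}$, and let $P=x^{-u}\sqrt{x/R}$ with $2\gamma\le u\le10\gamma$. Then $P\ge x^{6\gamma}$, and one has that
\[
\sum_{P<p\le2P}|g(p)m(x/p)-m(x)|\ll Px^{-\gamma}.
\]
\end{lemma}
\begin{proof}
The first claim holds because $\eta/6-10\gamma\ge6\gamma$. In case (a), we apply \eqref{fibre} and \eqref{Bp} to $g$ at $\alpha=0$, obtaining
\[
g(p)m(x/p)-m(x)=\frac1x\sum_{b=1}^{p-1}S_g(b/p;x)+O(x^\epsilon/p).
\]
The points $b/p$ are $1/x$-separated. By Lemmata \ref{sampling} and \ref{twist}, the sum in question is therefore $O(x^{1/2-\eta})$, which suffices.

In case (b), let $\Theta_p$ be the set of $\theta\in\Theta(\cQ)$ with denominator prime to $p$, and let $m_p$ be the corresponding part of $m$. Put $R_p=T\sum_{q\in\cQ,\,p|q}q$, so that $\sum_pR_p\ll R\log x$. Lemma \ref{fractions} gives $m(y)-m_p(y)\ll x^\epsilon(R_p/R)^{1/2}$ for $y\in\{x,x/p\}$. We may thus replace $m$ by $m_p$ at a total cost of $O(x^\epsilon P^{1/2})$.

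Multiplication by $p$ permutes $\Theta_p$. We multiply \eqref{fibre} by $p$, take absolute values, and integrate over the arcs about the points of $\Theta_p$. Estimating the term $B_p$ by Lemma \ref{fractions} and \eqref{Bp}, we obtain
\[
|g(p)m_p(x/p)-m_p(x)|\le R^{-1/2}\sum_{\theta\in\Theta_p}\sum_{b=1}^{p-1}\int_{-T/x}^{T/x}\Big|S_f\Big(\theta+\frac bp+\xi;x\Big)\Big|\d\xi+O(x^\epsilon P^{-1/2}).
\]
The denominator of $\theta+b/p$ is divisible by $p$, and this fraction together with $p$ determines $\theta$ and $b$. Each fraction therefore occurs $O(\log x)$ times as $p$ varies. All of them lie in $\Theta(\cQ')$, where $\cQ'=\{pq:P<p\le2P,\ q\in\cQ\}$ satisfies $TD(\cQ')\le2P^2R$. By Lemma \ref{fractions} and \eqref{hyp}, the sum in question is
\[
\ll x^\epsilon\big(R^{-1/2}x^{1/2-\eta}+P^2R^{1/2}x^{-1/2}+P^{1/2}\big)=Px^\epsilon\big(x^{u-\eta}+x^{-u}+P^{-1/2}\big)\ll Px^{-\gamma}.\qedhere
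\]
\end{proof}

This relation is rigid enough that one large value of $m$ controls all later values.

\begin{lemma}\label{rigid}
Fix $0<\omega\le\gamma/100$. Suppose that $x_0$ is large, that $R\le x_0^{1-\eta/2}$, and that $|m(x_0)|\ge x_0^{-\omega\gamma}$. Then there are complex numbers $C\ne0$ and $z$, with $-\omega\le\Re z\le0$, such that
\[
m(x)=Cx^z\big(1+O(x^{-\gamma/6})\big)\qquad(x\to\infty).
\]
\end{lemma}
\begin{proof}
For $x\ge x_0$, put $Y(x)=[x^{3\gamma}\sqrt{xR},\,x^{9\gamma}\sqrt{xR}]$. Let $y\in Y(x)$ and $|v|\le1$. Lemma \ref{relation} applies with $P=x/y$, both at $x$ and at $xe^v$. By Lemma \ref{primes} with $\zeta=x^{-\gamma/2}$, there is a prime $p\in(P,(1+\zeta)P]$ whose term in each of the two sums is $O(x^{-\gamma/2}\log x)$. For this prime, \eqref{cont} gives
\begin{equation}\label{pair}
m(x)=g(p)m(y)+O(x^{-\gamma/5}),\qquad m(xe^v)=g(p)m(ye^v)+O(x^{-\gamma/5}).
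\end{equation}
Call $x$ \emph{good} if $|m(x)|\ge x^{-\omega}$, and write $\rho_v(x)=m(xe^v)/m(x)$. If $x$ is good, then \eqref{pair} shows that $|m(y)|\gg x^{-\epsilon}|m(x)|$. Eliminating $g(p)$ then yields
\begin{equation}\label{ratio}
\rho_v(y)=\rho_v(x)+O(x^{-\gamma/6})\qquad(y\in Y(x),\ |v|\le1).
\end{equation}

The point $x_0$ is good, and on $Y(x_0)$ we have $x_0^{-\omega\gamma-\epsilon}\ll|m|\ll x_0^\epsilon$. This interval contains a geometric progression of ratio $e$ with at least $5\gamma\log x_0$ steps. Some step must have $|\rho_1(y)|\ge e^{-\omega/4}$, and so \eqref{ratio} gives $|\rho_1(x_0)|\ge e^{-\omega/2}$.

Put $x_n=x_0e^n$. The intervals $Y(x_n)$ and $Y(x_{n+1})$ overlap, so
\begin{equation}\label{step}
\rho_v(x_{n+1})=\rho_v(x_n)+O(x_n^{-\gamma/6})
\end{equation}
whenever both points are good. If $x_0,\dots,x_n$ are all good, it follows that $|\rho_1(x_n)|\ge e^{-\omega}$, and hence that $x_{n+1}$ is good. By induction, every $x_n$ is good.

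By \eqref{step}, there is a measurable function $\rho$ on $[-1,1]$ such that $\rho_v(x_n)=\rho(v)+O(x_n^{-\gamma/6})$. Apply \eqref{ratio} to the identity $\rho_{v+v'}(y)=\rho_v(y)\rho_{v'}(ye^v)$, with $y$ and $ye^v$ in $Y(x_n)$, and let $n\to\infty$. We find that $\rho(v+v')=\rho(v)\rho(v')$ whenever $v,v',v+v'\in[-1,1]$. Since $\rho(0)=1$, we have $\rho(v)=e^{zv}$ for some $z$, and $\Re z\ge-\omega$ because $|\rho(1)|\ge e^{-\omega}$. The errors are summable, so $m(x_n)x_n^{-z}$ tends to a non-zero limit $C$, and the stated formula follows. Finally, $\Re z\le0$ by \eqref{cont}.
\end{proof}

\begin{lemma}\label{small}
Suppose that \eqref{close} holds for no $\psi$ and no $\sigma<1$. Then there is a constant $0<c_0<\gamma$ such that every average of kind {\rm(b)} satisfies $m(x)\le x^{-c_0}$, provided that $x$ is large and $R\le x^{1-\eta/2}$.
\end{lemma}
\begin{proof}
Put $c_1=\gamma^2/100$. Suppose that some average of kind (a) is not $O(x^{-c_1})$. Then Lemma \ref{rigid} applies with $\omega=\gamma/100$. We insert its conclusion into Lemma \ref{relation}, with $P=x^{1/2-2\gamma}$, and obtain
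\[
\sum_{P<p\le2P}|f(p)\bar\chi(p)-p^z|\ll Px^{\omega-\gamma}+Px^{\epsilon-\gamma/12}\ll P^{1-\gamma/10}
\]
for all large $P$. If $\Re z<0$, this contradicts \eqref{class}. If $\Re z=0$, it gives \eqref{close}, with the primitive character inducing $\chi$. Hence $\sum_{n\le x}f(n)\bar\chi(n)\ll_\chi x^{1-c_1}$ for every $\chi$.

Given $a/q$, write $n=dn'$, where $(n',q)=1$ and every prime factor of $d$ divides $q$, and expand $e(adn'/q)$ in characters modulo $q$. The sum of $|f(d)|d^{c_1-1}$ over such $d$ converges, so $S_f(a/q;x)\ll_qx^{1-c_1}$. By partial summation, every average of kind (b) is $O_{\cQ,T}(x^{-c_1})$. None of these averages can therefore satisfy the conclusion of Lemma \ref{rigid} with $\omega=c_1/2$. The lemma follows with $c_0=c_1\gamma/2$.
\end{proof}

\begin{lemma}\label{support}
Under the hypothesis of Lemma \ref{small}, put $\delta=c_0/4$ and fix $L\ge1$. Let $N$ be a large integer, and let $\Phi$ be a convex combination of sums $S_f(\cdot;x)$ with $N\le x\le LN$. Then there is a $\delta$-dispersed set $A\subseteq\T_N$ such that
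\[
\sum_{\alpha\in\T_N\setminus A}\int_\alpha^{\alpha+1/N}|\Phi(\xi)|^2\d\xi\le N^{1-\delta}.
\]
\end{lemma}
\begin{proof}
By \eqref{hyp}, the cells on which $|\Phi|\le N^{1/2+\eta/2}$ contribute $O(N^{1-\eta/2})$. Divide the remaining points of $\T_N$ into $O(\log N)$ classes, so that on each cell of a given class $B$ the supremum of $|\Phi|$ lies in $(U,2U]$, where $U\ge N^{1/2+\eta/2}$. By Lemma \ref{sampling},
\[
|B|\ll N^{2+\epsilon}U^{-2}\le N^{1-\eta+\epsilon}.
\]

We thin out each class as follows. Whenever there are $q\in\N$ and $T\in\{1,2,4,\dots\}$ such that more than $qTN^{-2\delta}$ surviving points of $B$ satisfy $\|q\alpha\|\le qT/N$, we delete those points. The pairs $(q,T)$ used in this process satisfy $\sum qT\le N^{2\delta}|B|$, so only $O(\log N)$ values of $T$ occur.

For each such $T$, let $\cQ$ be the set of the corresponding $q$. The cells deleted by these pairs lie within $2LT/x$ of $\Theta(\cQ)$ for every $x\in[N,LN]$. We apply Lemma \ref{small} with $2LT$ in place of $T$ and with $R=2LN^{2\delta}|B|$. It shows that the integral of $|\Phi|^2$ over these cells is
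\[
\ll UR^{1/2}N^{-c_0}\ll N^{1-3\delta+\epsilon}.
\]
Let $A$ consist of the survivors from all the classes. The left side of \eqref{dispersed} is then $O(qTN^{-2\delta}\log N)$, so $A$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
In view of \S3, it remains to derive a contradiction from \eqref{hyp} and the hypothesis of Lemma \ref{small}. Take $\delta$ from Lemma \ref{support}, and $j_0,j_1,c$ from Lemma \ref{dilation}. By \eqref{class}, we may let $P\to\infty$ along a sequence of integers for which $P^{1-o(1)}$ primes $p\in(P/2,P]$ satisfy $|f(p)|\ge P^{-o(1)}$. Divide these primes into disjoint sets $\cP_j$ $(j_0<j\le j_1)$, each of size $P^{1-o(1)}$.

For $j_0\le j\le j_1$, let $\Phi_j(\alpha)$ be the average of $S_f(\alpha;P^{j_1}/(p_{j+1}\cdots p_{j_1}))$ over all choices of $p_i\in\cP_i$. Lemma \ref{support} applies to $\Phi_j$, with $N=P^j$ and $L=2^{j_1}$, and provides a $\delta$-dispersed set $A_j$. Let $\Psi_j$ be the restriction of $\Phi_j$ to the cells of $A_j$, and put
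\[
u_j(\alpha)=\Big(P^{-j}\int_\alpha^{\alpha+P^{-j}}|\Phi_j(\xi)|^2\d\xi\Big)^{1/2}\qquad(\alpha\in A_j).
\]
By Parseval's identity, $\|u_{j_1}\|_2\le P^{o(1)}$. The $n$th coefficient of $\Phi_{j_0}$ is $f(n)$ for $n\le P^{j_0}$. On considering products of $j_0$ distinct primes from our sets, we see that $\|u_{j_0}\|_2\ge P^{-o(1)}$.

Define an operator on $L^2(\R/\Z)$, of norm at most $P^{o(1)}$, by
\[
M_j\Psi(\beta)=\frac1{|\cP_j|}\sum_{p\in\cP_j}\frac1{pf(p)}\sum_{p\xi=\beta}\Psi(\xi).
\]
Since $j\delta\ge4$, it follows from \eqref{fibre}, \eqref{Bp} and Lemma \ref{support} that
\[
\|\Phi_{j-1}-M_j\Psi_j\|_2\le P^{j/2-1+o(1)}.
\]
Let $\Psi$ be the restriction of $\Phi_j$ to the cell of a single point $\alpha\in A_j$. Then the function $\beta\mapsto p^{-1}\sum_{p\xi=\beta}\Psi(\xi)$ has norm $(P^j/p)^{1/2}u_j(\alpha)$. It is supported on the cells of those $\beta\in\T_{P^{j-1}}$ with $\|p\alpha-\beta\|\le P^{1-j}$. The triangle inequality on each cell of $A_{j-1}$ therefore gives the pointwise bound
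\[
u_{j-1}\le P^{-1+o(1)}K_ju_j+u_{j-1}',\qquad\text{where }u_{j-1}'\ge0\text{ and }\|u_{j-1}'\|_2\le P^{-1/2+o(1)}.
\]
We iterate this bound, using the estimate $\|K_j\|_\op\ll P$ of Lemma \ref{sieve} below for the error terms. By Lemma \ref{dilation}, we obtain
\[
P^{-o(1)}\le\|u_{j_0}\|_2\le P^{-c+o(1)}+P^{-1/2+o(1)},
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment-thm}]
The formula $\kappa(f)=1-1/s_f$ follows from Theorem \ref{main-thm} if $s_f=2$, and from Lemmata \ref{upper} and \ref{lower} otherwise. The upper bounds for the other moments follow from Lemma \ref{upper}, or from Parseval's identity if $s_f=2$, together with H\"older's inequality.

By \eqref{class}, we have $\|S_f(\cdot;x)\|_2^2\ge x^{1-o(1)}$ along a sequence. Since $S_f\ll x^{1+\epsilon}$, the upper limit in the theorem is at least $s-1$. It is also at least $s\kappa(f)$. This is clear if $s\ge1$, and if $s<1<s_f$ it follows on bounding the first moment in terms of the moments of orders $s$ and $s_f$. If $s<1=s_f$, then $\kappa(f)=0$, while $\|S_f(\cdot;x)\|_s\ge|f(1)|=1$ by subharmonicity.
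\end{proof}

\section{The Dilation Estimate}

Relations of the shape $p\alpha\approx p'\alpha'$ between frequencies are central to the work of Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} and of Walsh \cite{Walsh} on Fourier uniformity. From those papers we take the ideas of following such relations along walks and of strengthening them by means of auxiliary primes. Our choice of scale in Lemma \ref{witness} is in the spirit of Tao's entropy decrement argument \cite{Tao}.

The plan is as follows. To each walk in $A_j$ we attach a vector in $\Z^3$. If Lemma \ref{dilation} fails, we find a random prime $\ell$ which divides the determinant attached to three suitable walks, but which those walks do not determine. The determinant must then often vanish, so that many walks have their vectors in one plane. Dispersion rules this out.

Fix $\delta\in(0,1)$, and put
\[
j_0=\lceil4/\delta\rceil,\qquad j_*=\lceil2j_0/\delta\rceil,\qquad L=\lceil2/\delta\rceil,\qquad\nu=\delta/30.
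\]
Choose $j_1$ so large that $\Lambda=\sum_{j_0<j\le j_1}1/j$ satisfies
\begin{equation}\label{Lambda}
\Lambda/7-1>j_*+L/\nu.
\end{equation}
In this section implicit constants depend only on $\delta$, and $o(1)$ refers to the limit $P\to\infty$. \emph{All entropies are taken to the base $P$.} Thus a random prime $p\le P$ has entropy at most $1$, and a variable with $O(1)$ values has entropy $o(1)$.

An \emph{edge of level $j$} is a triple $\be=(\alpha,p,\beta)$ with $\alpha\in\T_{P^j}$, $\beta\in\T_{P^{j-1}}$, $P/2<p\le P$ and $\|p\alpha-\beta\|\le3P^{1-j}$. We call $\alpha$ its \emph{top} and $\beta$ its \emph{bottom}. The edges counted by $K_j$ are called \emph{proper}. The \emph{defect} of a random edge is
\begin{equation}\label{defect}
\Delta(\be)=1+\tfrac12H(\alpha)+\tfrac12H(\beta)-H(\be)=1-\tfrac12H(\be\mid\alpha)-\tfrac12H(\be\mid\beta).
\end{equation}

\begin{lemma}\label{sieve}
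Let $j_0\le j\le j_1$, and consider a set of edges of level $j$ with at most $P^{j-1}$ distinct tops. Let $E_p(\beta,\alpha)$ be $1$ if $(\alpha,p,\beta)$ is in the set, and $0$ otherwise. Then one has that
\[
\Big\|\sum_pE_p^*E_p\Big\|_\op\ll P\qquad\text{and}\qquad\Big\|\sum_pE_p\Big\|_\op\ll P.
\]
Moreover, every random edge $\be=(\alpha,p,\beta)$ in the set satisfies
\begin{equation}\label{nonneg}
\Delta(\be)\ge\tfrac12\big(1-H(p\mid\beta)\big)-o(1)\ge-o(1).
\end{equation}
\end{lemma}
\begin{proof}
Put $M=P^{j-1}$. The entry of $\sum_pE_p^*E_p$ at $(\alpha,\alpha')$ is $\ll\#\{p:\|p(\alpha-\alpha')\|\le6/M\}$. We majorize this condition by a Fej\'er kernel. For a non-negative function $u$ on the tops, with $\widehat u(n)=\sum_\alpha u(\alpha)e(n\alpha)$, this gives
\[
\sum_p\|E_pu\|_2^2\ll\frac1M\sum_{P/2<p\le P}\ \sum_{|n|\le M}|\widehat u(np)|^2.
\]
Since $|\widehat u(0)|^2\le M\|u\|_2^2$, the terms with $n=0$ contribute $O(P\|u\|_2^2)$. A non-zero integer of size at most $P^j$ has $O(1)$ representations as $np$. The other terms thus contribute $O(P\|u\|_2^2)$, by Parseval's identity modulo $P^j$. This proves the first bound, and the second follows by the Cauchy--Schwarz inequality.

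Now regard $\be$ as joining the vertex $\alpha$ to the vertex $(p,\beta)$. By the first bound, the resulting graph has norm $O(P^{1/2})$. Lemma \ref{variational} gives $H(\be)\le\frac12H(\alpha)+\frac12H(p,\beta)+\frac12+o(1)$, which is \eqref{nonneg}.
\end{proof}

We next introduce walks. Fix a level $j\in(j_0,j_1]$, put $N=P^j$, and represent points of $\R/\Z$ by real numbers in $[0,1)$. A \emph{walk} $\bw$ of length $k$ from $x_0$ to $x_k$ is a sequence of $2k$ proper edges of level $j$, of the form
\[
(x_{s-1},p_s,y_s),\quad(x_s,p_s',y_s)\qquad(1\le s\le k).
\]
It is \emph{simple} if its $2k$ primes are distinct. Let $b_s$ be the integer nearest to $p_sx_{s-1}-p_s'x_s$, and put $g_s(\xi)=(p_s\xi-b_s)/p_s'$. Then $x_s=g_s(x_{s-1})+O(1/N)$. We write
\begin{equation}\label{affine}
g_\bw(\xi)=g_k\circ\dots\circ g_1(\xi)=\frac{m\xi-b}{m'},\qquad m=p_1\cdots p_k,\quad m'=p_1'\cdots p_k',
\end{equation}
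and we attach to the walk the vector $v(\bw)=(m,m',b)\in\Z^3$. By a \emph{plane} we mean a two-dimensional subspace of $\Q^3$.

\begin{lemma}\label{planes}
Let $k=Lj$. For any $x_0,x_k\in A_j$ and any plane $\Pi$, there are $O(P^{2k}/N)$ simple walks $\bw$ of length $k$ from $x_0$ to $x_k$ with $v(\bw)\in\Pi$.
\end{lemma}
\begin{proof}
We begin with two observations about simple walks of any length $n\le k$. First, the point $x_0$ and the vector $v(\bw)$ leave $O(1)$ possibilities for $\bw$. Indeed, there are $O(1)$ ways to order the primes. We have $b\equiv b_1p_2\cdots p_n\pmod{p_1'}$ and $b_1\ll P$, so there are $O(1)$ choices for $b_1$, and hence for $x_1$ and $y_1$. The vector of the rest of the walk is then known, and we may continue by induction.

Secondly, let $r,r'$ be rationals with least common denominator $q$, and put $T=1+N|x_0-r|$. We claim that
\begin{equation}\label{lattice}
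\#\{\text{simple walks of length $n$ from $x_0$ to $x_n$ with }g_\bw(r)=r'\}\ll1+\frac{P^{2n}}{qT}.
\end{equation}
For such a walk we have $b=mr-m'r'$. Hence $(m,m')$ determines $v(\bw)$, and lies in a fixed sublattice of $\Z^2$ of index $q$. Since $x_n=g_\bw(x_0)+O(1/N)$, it also lies in the region
\[
0\le m,m'\le P^n,\qquad m(x_0-r)-m'(x_n-r')\ll P^n/N.
\]
This region is convex, contains the origin, and has area $O(P^{2n}/T)$. As $m$ and $m'$ are coprime, distinct pairs lie on distinct rays from the origin. Pairs on consecutive rays span with the origin non-overlapping triangles of area at least $q/2$. This proves \eqref{lattice}.

Suppose that the equation of $\Pi$ does not involve $b$. Then it determines $m$ and $m'$. Each $b_s$ has $O(P)$ values, so there are $O(P^k)$ walks, and $P^k\le P^{2k}/N$.

Otherwise $\Pi$ has an equation $b=mr-m'r'$, which says that $g_\bw(r)=r'$. Define $q$ and $T$ as above. If $qT\ge N$, then \eqref{lattice} suffices, so suppose that $qT<N$. Put $r_s=g_s\circ\dots\circ g_1(r)$. The denominator of $qr_s$ divides $p_1'\cdots p_s'$. Working backwards from $r'$, we see that it also divides $p_{s+1}\cdots p_k$. Since the walk is simple, $qr_s\in\Z$. Moreover, $1+N|x_s-r_s|\asymp T$ for every $s$.

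Divide the walk into $L$ blocks of length $j$, and choose the blocks in turn. Suppose that the next block starts at $x_s$, and let $q'\mid q$ be the least common denominator of $r_s$ and $r_{s+j}$. Then $\|q'x_{s+j}\|\ll q'T/N$. Given $q'$, the bound \eqref{dispersed} leaves $O(q'TN^{-\delta})$ choices for $x_{s+j}$, and each of these leaves $O(1)$ choices for $r_{s+j}$. By \eqref{lattice}, there are then $O(N^2/(q'T))$ choices for the block. Summing over $q'$, we find at most $N^{2-\delta+o(1)}$ possibilities for each block. Since $L\delta\ge2$, the number of walks is at most $N^{2L-2+o(1)}\ll P^{2k}/N$.
\end{proof}

Suppose from now on that Lemma \ref{dilation} fails for our $j_0$ and $j_1$, whatever the value of $c$. Then we may let $P\to\infty$ through a sequence of examples in which
\begin{equation}\label{large}
\|K_{j_0+1}\cdots K_{j_1}\|_\op\ge P^{j_1-j_0-o(1)}.
\end{equation}
Since $|A_j|\le P^{j-4}$, Lemma \ref{sieve} applies to the proper edges of each level.

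\begin{lemma}\label{chain}
There are random proper edges $\be_j=(\alpha_j,\ell_j,\alpha_{j-1})$ of levels $j_0<j\le j_1$, and a set $J$ of these levels, with the following properties.
\begin{itemize}
\item[(i)] Given $\alpha_{j-1}$, the edge $\be_j$ is independent of $(\be_i)_{i<j}$.
\item[(ii)] One has $\Delta(\be_j)=o(1)$ for every $j$.
\item[(iii)] One has $\sum_{j\in J}1/j\ge\Lambda/7-1$. For $j\in J$, at most $P^{7/4}$ of the possible values of $\be_j$ have any given bottom.
\end{itemize}
\end{lemma}
\begin{proof}
The matrix in \eqref{large} counts sequences $(\be_j)$ of this shape according to $\alpha_{j_0}$ and $\alpha_{j_1}$. Choose a distribution on them giving equality in Lemma \ref{variational}, and write $H_j=H(\alpha_j)$. By \eqref{defect},
\begin{equation}\label{up}
H(\be_j\mid\alpha_{j-1})=1+\tfrac12(H_j-H_{j-1})-\Delta(\be_j).
\end{equation}
The entropy of the whole sequence is at most $H_{j_0}+\sum_jH(\be_j\mid\alpha_{j-1})$, so \eqref{large} gives $\sum_j\Delta(\be_j)\le o(1)$. By \eqref{nonneg}, every defect is $o(1)$.

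Call a value of $\be_j$ \emph{likely} if its probability, given its bottom, is at least $P^{-7/4}$. At most $P^{7/4}$ likely values share a bottom. The probability that $\be_j$ is not likely is at most $\frac47H(\be_j\mid\alpha_{j-1})$. Since $0\le H_j\le j$, partial summation gives $\sum_j(H_j-H_{j-1})/j\le\Lambda+1$. Let $\mathbf J$ be the random set of those $j$ for which $\be_j$ is likely. By \eqref{up}, the expectation of $\sum_{j\in\mathbf J}1/j$ is at least
\[
\Lambda-\tfrac47\big(\tfrac32\Lambda+\tfrac12\big)-o(1)=\tfrac17\Lambda-\tfrac27-o(1).
\]
Hence there is a set $J$ with $\sum_{j\in J}1/j\ge\Lambda/7-1$ and $\PP(\mathbf J=J)\gg1$.

As $H(\mathbf J)=o(1)$, the defect of $\be_j$ conditional on the value of $\mathbf J$ is $o(1)$ on average. By \eqref{nonneg}, it is at least $-o(1)$ for every such value. Thus (ii) and (iii) hold after conditioning on $\mathbf J=J$. These properties involve only the laws of the individual edges. We may therefore arrange (i) by resampling each $\be_j$ in turn from its law given $\alpha_{j-1}$.
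\end{proof}

We now choose the auxiliary prime. We have $H(\alpha_{j_*})\le(1-\delta)j_*\le(1-\delta/2)(j_*-j_0)$, so there is an index $a\in(j_0,j_*]$ with
\begin{equation}\label{slope}
H(\alpha_a)-H(\alpha_{a-1})\le1-\delta/2.
\end{equation}
Put $\ell=\ell_a$. For a point $x$ of $\T_{P^i}$, let $\bar x$ be the point of $\T_{P^{i-1}}$ whose cell contains $\ell x$; the level $i$ will be clear from the context. We define
\[
\br_i=(\alpha_i,\ell,\bar\alpha_i)\quad(a\le i\le j_1),\qquad\bar\be_i=(\bar\alpha_i,\ell_i,\bar\alpha_{i-1})\quad(a<i\le j_1).
\]
Then $\br_i$ is an edge of level $i$. The triangle inequality gives $\|\ell_i\bar\alpha_i-\bar\alpha_{i-1}\|\le3P^{2-i}$, so $\bar\be_i$ is an edge of level $i-1$. Its top takes at most $P|A_i|\le P^{i-3}$ values. Thus \eqref{nonneg} applies to both $\br_i$ and $\bar\be_i$.

\begin{lemma}\label{witness}
There is a level $j\in J$ with $j>a$ such that
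\begin{gather}
H(\ell\mid\bar\alpha_j)=1-o(1),\qquad H(\alpha_j\mid\ell,\bar\alpha_j)\le\tfrac12-\tfrac\delta4+o(1),\label{w1}\\
H(\be_j\mid\ell,\alpha_j)+H(\be_j\mid\ell,\alpha_{j-1})\ge2-\frac\nu{Lj}-o(1).\label{w2}
\end{gather}
\end{lemma}
\begin{proof}
We first show that $\Delta(\br_i)=o(1)$ for all $i\ge a$. This holds for $i=a$, because $\bar\alpha_a$ and $\alpha_{a-1}$ determine each other up to $O(1)$ choices. For $i>a$, Lemma \ref{chain}(i) gives
\begin{align*}
H(\be_i)+H(\br_{i-1})-H(\alpha_{i-1})=H(\be_i,\ell)&=H(\br_i,\ell_i)+o(1)\\
&\le H(\br_i)+H(\bar\be_i)-H(\bar\alpha_i)+o(1).
\end{align*}
By \eqref{defect}, this says that
\[
\Delta(\br_i)+\Delta(\bar\be_i)\le\Delta(\br_{i-1})+\Delta(\be_i)+o(1).
\]
The claim follows by induction, using \eqref{nonneg} and Lemma \ref{chain}(ii).

Another application of \eqref{nonneg} gives $H(\ell\mid\bar\alpha_i)=1-o(1)$. Put $h_i=1-H(\ell\mid\alpha_i)$, which lies in $[0,1]$. The second expression in \eqref{defect}, applied to $\br_i$, now shows that
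\[
H(\alpha_i\mid\ell,\bar\alpha_i)=h_i+o(1).
\]
Since $\Delta(\be_a)=o(1)$, we have $h_a=\frac12(H(\alpha_a)-H(\alpha_{a-1}))+o(1)$, which is at most $\frac12-\frac\delta4+o(1)$ by \eqref{slope}. For $i>a$, Lemma \ref{chain}(i) gives $H(\ell\mid\be_i)=H(\ell\mid\alpha_{i-1})$, and therefore
\[
h_{i-1}-h_i=I(\be_i;\ell\mid\alpha_i)\ge0.
\]
Thus \eqref{w1} holds for every $j>a$.

The differences $h_{i-1}-h_i$ have sum at most $1$. By \eqref{Lambda} and Lemma \ref{chain}(iii), the sum of $1/j$ over those $j\in J$ exceeding $a$ is greater than $L/\nu$. One such $j$ must therefore satisfy $h_{j-1}-h_j\le\nu/(Lj)$. By Lemma \ref{chain}(i) once more, the left side of \eqref{w2} equals $2-2\Delta(\be_j)-(h_{j-1}-h_j)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dilation}]
Take $j$ from Lemma \ref{witness}, and put $N=P^j$ and $k=Lj$. We construct a random walk $\bw$ of length $k$, with all choices made conditionally on $\ell$. Start at a point $x_0$ distributed as $\alpha_j$. Then alternately sample an edge from the law of $\be_j$ given its top, and from the law of $\be_j$ given its bottom. Given $\ell$, each edge of $\bw$ has the same law as $\be_j$. By \eqref{w2},
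\begin{equation}\label{walk}
H(\bw\mid\ell,x_0)\ge2k-\nu-o(1).
\end{equation}
Let $\bar\bw$ be the sequence obtained by replacing each edge $(x,p,y)$ of $\bw$ by $(\bar x,p,\bar y)$. Each of its edges has the law of $\bar\be_j$. By \eqref{defect} and \eqref{nonneg},
\begin{equation}\label{barwalk}
H(\bar\bw\mid\bar x_0)\le k\big(H(\bar\be_j\mid\bar\alpha_j)+H(\bar\be_j\mid\bar\alpha_{j-1})\big)\le2k+o(1).
\end{equation}

We first show that $\bar\bw$ reveals little about $\ell$. The data $\ell$, $x_0$ and $\bar\bw$ leave $O(1)$ possibilities for $\bw$. Indeed, $x_{s-1}$ and $p_s$ leave $O(1)$ choices for $y_s$. Two candidates for $x_s$ then differ by some $\xi$ with $\|p_s'\xi\|\ll P/N$ and $\|\ell\xi\|\ll P/N$. The primes $p_s'\in\cP_j$ and $\ell\in\cP_a$ are distinct, and $N\ge P^3$, so this forces $\|\xi\|\ll1/N$. It now follows from \eqref{walk} and \eqref{barwalk} that
\[
I(\bar\bw;\ell,x_0\mid\bar x_0)=H(\bar\bw\mid\bar x_0)-H(\bar\bw\mid\ell,x_0)\le\nu+o(1).
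\]
Write $Z=(\ell,x_0,x_k)$ and $\bar Z=(\bar x_0,\bar x_k)$. Note that $\bar Z$ is determined by $Z$, and also by $\bar\bw$. From the last display and \eqref{w1} we obtain
\begin{gather*}
H(\ell\mid\bar\bw)\ge1-\nu-o(1),\\
I(\bar\bw;Z\mid\bar Z)\le I(\bar\bw;\ell,x_0\mid\bar x_0)+H(x_k\mid\ell,\bar x_k)\le\tfrac12-\tfrac\delta4+\nu+o(1).
\end{gather*}

Let $\bw_1,\bw_2,\bw_3$ be copies of $\bw$ which share the same $Z$ and are independent given $Z$. For $n=2,3$, we have
\[
I(\ell;\bar\bw_n\mid\bar\bw_1,\dots,\bar\bw_{n-1})\le H(\bar\bw_n\mid\bar Z)-H(\bar\bw_n\mid Z)=I(\bar\bw;Z\mid\bar Z).
\]
Consequently,
\begin{equation}\label{hidden}
H(\ell\mid\bar\bw_1,\bar\bw_2,\bar\bw_3)\ge\tfrac\delta2-3\nu-o(1)=12\nu-o(1).
\end{equation}

We next show that $\ell$ divides a determinant formed from the $\bar\bw_n$. Define $\bar b_s$ and $v(\bar\bw)=(m,m',\bar b)$ as in \eqref{affine}, using the points $\bar x_s$ in place of $x_s$. With $c_s=\lfloor\ell x_s\rfloor$, we have $\bar x_s=\ell x_s-c_s+O(P/N)$. Hence $\bar b_s=\ell b_s-p_sc_{s-1}+p_s'c_s$, since the two sides are integers differing by $O(P^2/N)$. On composing the affine maps, we obtain
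\[
\bar b=\ell b-mc_0+m'c_k.
\]
The integers $c_0$ and $c_k$ depend only on $Z$. Therefore
\[
\det\big(v(\bar\bw_1),v(\bar\bw_2),v(\bar\bw_3)\big)=\ell\det\big(v(\bw_1),v(\bw_2),v(\bw_3)\big).
\]
The left side is determined by the $\bar\bw_n$ and has size $P^{O(1)}$. If it is non-zero, it has $O(1)$ prime factors exceeding $P/2$, and so leaves $O(1)$ possibilities for $\ell$. By \eqref{hidden}, both determinants must vanish with probability at least $12\nu-o(1)$.

For each value of $Z$, choose a plane $\Pi_Z$ maximizing the conditional probability that $v(\bw)\in\Pi_Z$. Let $\cG$ be the event $v(\bw)\in\Pi_Z$. If the determinants vanish, then either $v(\bw_2)$ lies on the line spanned by $v(\bw_1)$, or $v(\bw_3)$ lies in the plane spanned by the other two vectors. By conditional independence, each of these events has probability at most $\PP(\cG)$. Thus
\begin{equation}\label{often}
\PP(\cG)\ge6\nu-o(1).
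\end{equation}

It remains to bound $\PP(\cG)$ from above. Let $E_p$ be the matrices of Lemma \ref{sieve} for the set of possible values of $\be_j$, and put $E=\sum_pE_p$. The walks made from these edges are counted, according to their endpoints, by the matrix $(E^*E)^k$, which has norm $O(P^{2k})$. We have
\[
\Big\|\sum_pE_p^*E_p\Big\|_\op\ll P\qquad\text{and}\qquad\Big\|\sum_pE_pE_p^*\Big\|_\op\ll P^{7/4}.
\]
The second bound holds because the matrix is symmetric and, by Lemma \ref{chain}(iii), has row sums $O(P^{7/4})$. Now recall the Cauchy--Schwarz inequality for matrices,
\[
\Big\|\sum_pX_pBY_p\Big\|_\op\le\Big\|\sum_pX_pX_p^*\Big\|_\op^{1/2}\|B\|_\op\Big\|\sum_pY_p^*Y_p\Big\|_\op^{1/2}.
\]
We apply it with $X_p,Y_p\in\{E_p,E_p^*\}$ and with $B$ a product of factors $E$ and $E^*$. It shows that the walks having the same prime in two prescribed positions are counted by a matrix of norm $O(P^{2k-2+7/4})$. Hence the walks which are not simple are counted by a matrix of norm $O(P^{2k-1/4})$.

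Fix a value of $\ell$. By Lemma \ref{planes}, the simple walks belonging to $\cG$ are counted by a matrix of norm $O(|A_j|P^{2k}/N)=O(P^{2k-4})$. All the walks belonging to $\cG$ are therefore counted by a matrix of norm $O(P^{2k-1/4})$. We apply Lemma \ref{variational} conditionally on $\ell$ and on whether $\cG$ occurs. Since $H(x_k\mid\ell)=H(x_0\mid\ell)$, this gives
\[
H(\bw\mid\ell)\le H(x_0\mid\ell)+2k-\tfrac14\PP(\cG)+o(1).
\]
Comparing with \eqref{walk}, we find that $\PP(\cG)\le4\nu+o(1)$. This contradicts \eqref{often}. Hence \eqref{large} is impossible, and the lemma is proved.
\end{proof}

We close by noting that the proof of Theorem \ref{main-thm} uses \eqref{hyp} at all large scales. It therefore gives no lower bound at a prescribed value of $x$, and the example of Bazin and Klurman shows that no positive power of $x$ is a lower bound at every scale in this generality.

\end{document}
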